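# Counting colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** In an edge coloring model each color occurs exactly once at every vertex of a lattice. The entropy of three colors on the honeycomb lattice and of four colors on the square lattice has been calculated by Bethe Ansatz, under an assumption about the roots of the leading eigenvalue. We show that these two problems belong to an infinite solvable family, with any number of colors, in which an edge carries a prescribed number of them. We obtain the entropy of the whole family in closed form and prove it, with bounds valid at every finite size. The proof uses no Bethe roots. We also find a Yang-Baxter structure with positive weights that connects the four-coloring problem to the octagonal rectangle-triangle tiling.

## 1. Colorings and tilings

Few counting problems on planar lattices have been solved exactly. One of them is the coloring of the edges of the honeycomb lattice in three colors, treated by Baxter [1] and later related to the Yang-Baxter (YB) equation by Reshetikhin [2]. Nienhuis [3] added a second one, the coloring of the edges of the square lattice in four colors. He derived its Bethe Ansatz (BA) equations in sparse sectors and checked them numerically in the others. Dei Cont and Nienhuis [4] then calculated the entropy, and Jacobsen and Zinn-Justin [5] wrote the transfer matrix as a product of $sl_4$ R-matrices.

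Both entropy calculations assume that the largest eigenvalue belongs to a particular distribution of Bethe roots. For the six-vertex model such statements are now theorems [6,7]. The coloring problems need a nested BA, and for them we know of no such proof. The inversion relation method [8] avoids the roots, but it assumes that the free energy is analytic in a strip.

Here we remove the assumption and the restriction to three or four colors. Unitarity and crossing bound the free energy from above by a harmonic function of the spectral parameter. A known polynomial vector bounds its average along a line from below. The two bounds meet, and the maximum principle then forces equality in the whole strip.

The four-coloring problem arose in [3] during a search for the YB structure of the octagonal rectangle-triangle tiling [9]. The solution found there required negative weights. In section 7 we obtain one with positive weights.

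## 2. Colorings with $N$ colors

Draw the square lattice diagonally and divide its vertices into a black and a white sublattice. Give the edges that leave a black vertex to the north-east, north-west, south-west and south-east the multiplicities $a,b,c,d$, and let
$$N=a+b+c+d .$$
A coloring assigns to each edge of multiplicity $r$ a set of $r$ out of $N$ colors, such that every color occurs once at every vertex. These are the edge colorings of a multiweb in the sense of [10].

We allow one multiplicity to vanish, which gives the honeycomb lattice. We turn the lattice so that $a$ is the smallest.

Take the black vertices $(2j,2i)$ with $0\le i\le m$ and the white vertices $(2j-1,2i-1)$ with $1\le i\le m$, in both cases with $1\le j\le n$. Let $Z_{m,n}$ be the number of colorings of all edges touching these vertices, with the rule imposed at these vertices only.

**Theorem 1.** *Put $w(0)=1$ and*
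$$w(r)=\frac{\Gamma(r/N)}{2\pi}\prod_{j=1}^{r-1}\frac1{2\sin(\pi j/N)},\qquad W=2\pi N\,w(a)\,w(b)\,w(c)\,w(d). \tag{1}$$
*Then for all $m,n\ge1$*
$$W^{mn}\le Z_{m,n}\le 4^{N(2m+n)}\,W^{mn}. \tag{2}$$

Thus $\log W$ is the entropy per pair of vertices. Some cases are listed below.

| lattice | multiplicities | $W$ |
|---|---|---|
| honeycomb | $1,1,1$ | $3\,\Gamma(1/3)^3/(4\pi^2)$ |
| square | $1,1,1,1$ | $\Gamma(1/4)^4/(2\pi^3)$ |
| square | $1,1,1,2$ | $5\,\Gamma(1/5)^3\,\Gamma(2/5)/(16\pi^3\sin\frac\pi5)$ |
| honeycomb | $2,2,2$ | $3\,\Gamma(1/3)^3/(2\pi^2)$ |

The first two lines are the values of [1] and [4]. The entropy is a sum of contributions of single edges, and does not depend on their order around the vertex. For large $N$ an edge contributes
$$-\frac N\pi\int_0^{\pi r/N}\log(2\sin\theta)\,d\theta+o(N).$$
This is the Lobachevsky function known from the entropy of domino tilings [11].

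## 3. The Yang-Baxter structure

Let $V=\mathbb C^N$ have one orthonormal basis vector for each color. We picture the factors of a tensor power of $V$ as strands, each with a complex rapidity. When neighboring strands with rapidities $z_i$ and $z_{i+1}$ are exchanged, we apply $R_i(z_i-z_{i+1})$, where
$$R_i(u)=\frac{1-uP_i}{1+u}$$
and $P_i$ permutes the two factors. These operators satisfy $R_i(u)R_i(-u)=1$ and the YB equation
$$R_i(u)R_{i+1}(u+v)R_i(v)=R_{i+1}(v)R_i(u+v)R_{i+1}(u).$$
They act as the identity on antisymmetric tensors, and $R_i(1)$ is the antisymmetrizer.

We use the standard fusion procedure [12]. A *$p$-string* with center $u$ consists of $p$ adjacent strands with rapidities $u+i-\frac{p+1}2$, $i=1,\dots,p$, from left to right. It carries the space $\Lambda^p\subset V^{\otimes p}$ of antisymmetric tensors. This space has an orthonormal basis $e_S$, labelled by the sets $S$ of $p$ colors.

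Moving a $p$-string with center $u$ to the right across a $k$-string with center $0$ takes $pk$ exchanges, with arguments
$$u_{ij}=u+i-j+\tfrac{k-p}2 .$$
By the YB equation $R_i(1)$ can be pulled through a third strand, so the antisymmetry of each string separately is preserved. We obtain a rational function
$$R^{pk}(u):\Lambda^p\otimes\Lambda^k\to\Lambda^k\otimes\Lambda^p,$$
which again solves the YB equation. From now on $p+k\le N$ and $h=(p+k)/2$.

Under $gl_N$ the space $\Lambda^p\otimes\Lambda^k$ is the sum of irreducible spaces $V_r$, $0\le r\le\min(p,k)$, whose Young diagrams have columns $p+k-r$ and $r$. Let $\Pi_r$ be the orthogonal projections and $\sigma$ the flip of the two factors. Then
$$R^{pk}(u)=(-1)^{pk}\,\sigma\sum_r\Pi_r\prod_{s=0}^{r-1}\frac{u-h+s}{u+h-s}. \tag{3}$$

This formula is known, and we recall its derivation by the method of [13]. For $X\in gl_N$ put
$$J_z=\sum_i z_iX_i-\tfrac12\sum_{i<j}[X_i,P_{ij}].$$
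Direct multiplication gives $R_i(z_i-z_{i+1})J_z=J_{s_iz}R_i(z_i-z_{i+1})$, where $s_i$ exchanges $z_i$ and $z_{i+1}$. In particular $J_z$ preserves the antisymmetry of a string.

Let $X'$ and $X''$ be the actions on $\Lambda^p$ and $\Lambda^k$, and let $\Omega$ be the sum of the $P_{ij}$ between the two strings. The operator $\bar R=\sigma^{-1}R^{pk}=\sum_r\rho_r\Pi_r$ then obeys
$$\bar R\,\big(uX'-\tfrac12[X',\Omega]\big)=\big(uX'+\tfrac12[X',\Omega]\big)\,\bar R .$$
The operator $X'$ connects $V_r$ only to $V_r$ and $V_{r\pm1}$. No block $\Pi_{r+1}X'\Pi_r$ vanishes for all $X$, because the $X'$ and $X''$ together act irreducibly. The eigenvalue of $\Omega$ is the content sum of the diagram up to a constant, so it increases by $2(h-r)$ from $V_r$ to $V_{r+1}$. Hence
$$(u+h-r)\rho_{r+1}=(u-h+r)\rho_r .$$
Since $R^{pk}$ is the identity on $V_0=\Lambda^{p+k}$, this proves (3).

We need three consequences.

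**(i)** For $\operatorname{Re}u\ge0$ the matrix $R^{pk}(u)$ is holomorphic and has operator norm at most one. For imaginary $u$ it is unitary.

**(ii)** $R^{pk}(h)$ is the orthogonal projection onto $\Lambda^{p+k}$.

**(iii)** $R^{a,a+b}(b/2)$ is the inclusion $\Lambda^a\otimes\Lambda^{a+b}\subset\Lambda^a\otimes\Lambda^b\otimes\Lambda^a$, followed by the projection of the first two factors onto $\Lambda^{a+b}$.

The first two can be read off from (3). For the third, note that for $p=k$ the flip anticommutes with $X'-X''$. Its eigenvalues on the $V_r$ therefore alternate, and (3) gives $R^{aa}(0)=1$. Now view the $(a+b)$-string as a $b$-string followed by an $a$-string, so that
$$R^{a,a+b}(u)=\big(1\otimes R^{aa}(u-\tfrac b2)\big)\big(R^{ab}(u+\tfrac a2)\otimes1\big),$$
and put $u=b/2$.

## 4. An upper bound from crossing

Define, in the strip $0\le\operatorname{Re}u\le N/2$,
$$f_{pk}(u)=-\operatorname{Re}\int_0^\infty 2e^{-(N+1)y}\,\frac{\sinh py\,\sinh ky\,\sinh 2uy}{\sinh y\,\sinh Ny}\,\frac{dy}y . \tag{4}$$
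Let $G$ be the operator that moves $m$ strings, of lengths $p_i$ and centers $u_i$, across $n$ strings of length $k$ and center $0$. It is the partition function of an $m\times n$ grid, seen as a matrix in the boundary states. We call the moving strings horizontal and the others vertical. This section and the next prove the following.

**Theorem 2.** *If $p_i+k\le N$ and $0<\operatorname{Re}u_i<N/2$ for all $i$, then*
$$1\le\|G\|\,\exp\Big(-n\sum_if_{p_ik}(u_i)\Big)\le\prod_i\binom N{p_i}^{2\operatorname{Re}u_i/N}. \tag{5}$$

We start with the properties of $f_{pk}$. It is bounded and continuous in the closed strip, harmonic inside, and zero on the imaginary axis. On the other edge of the strip
$$f_{pk}(u)=\log|\kappa(u)|,\qquad\kappa(u)=\prod_{i,j}\frac{u_{ij}}{1+u_{ij}}\qquad(\operatorname{Re}u=N/2).$$
To see this, sum the identity
$$\log\Big|\frac v{1+v}\Big|=-\operatorname{Re}\int_0^\infty2e^{-(2v+1)y}\sinh y\,\frac{dy}y$$
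over $v=u_{ij}$. Finally, for $u=\xi+{\rm i}\eta$ with $0<\xi<N/2$, formula (4) is the cosine transform in $\eta$ of a smooth, exponentially decaying function. Fourier inversion at $y=0$ gives
$$\int_{-\infty}^\infty f_{pk}(\xi+{\rm i}\eta)\,d\eta=-\frac{2\pi\xi\,pk}N . \tag{6}$$

Next we show that *on the line $\operatorname{Re}u=N/2$ the matrix $\bar R^{\rm t}(u)/\kappa(u)$ is unitary*. Here t denotes transposition in the factor $\Lambda^p$.

For two single strands $\bar R(v)=(P-v)/(1+v)$. Since $(P^{\rm t})^2=NP^{\rm t}$, we have
$$\bar R^{\rm t}(v)\,\bar R^{\rm t}(N-v)=\frac v{1+v}\cdot\frac{N-v}{1+N-v}.$$
Before restriction to antisymmetric tensors, the transposed matrix of two strings is the ordered product
$$\mathcal R(u)=\prod_{i=1}^p\prod_{j=1}^k\bar R^{\rm t}_{ij}(u_{ij}).$$
Invert it factor by factor and use $N-u_{ij}=(N-u)_{p+1-i,\,k+1-j}$. The result is
$$\mathcal R(u)^{-1}=\frac{\omega\,\mathcal R(N-u)\,\omega}{\kappa(u)\kappa(N-u)},$$
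where $\omega$ reverses the order of the strands in both strings.

The operator $\mathcal R$ preserves $(\Lambda^p)^\perp\otimes V^{\otimes k}$ and $V^{\otimes p}\otimes\Lambda^k$. Hence $\Lambda^p\otimes\Lambda^k$ is a subquotient, and compression to it commutes with inversion. There $\omega=\pm1$, so the fused matrix satisfies
$$\bar R^{\rm t}(u)\,\bar R^{\rm t}(N-u)=\kappa(u)\,\kappa(N-u).$$
Moreover $\bar R^{\rm t}$ commutes with the action of $U(N)$ on $(\Lambda^p)^*\otimes\Lambda^k$, which is multiplicity free. It is therefore a combination of fixed real orthogonal projections, with coefficients that are real rational functions of $u$. On our line $N-u=\bar u$, so each coefficient has modulus $|\kappa(u)|$, as claimed.

Now consider a single row. Up to a permutation of tensor factors it is $M(u)=\bar R_{0n}\cdots\bar R_{01}$, where $0$ labels the horizontal string. On the imaginary axis $\|M\|=1$. On the other edge of the strip $M^{\rm t}=\bar R^{\rm t}_{01}\cdots\bar R^{\rm t}_{0n}$ has norm $|\kappa|^n$.

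As block matrices in the space $0$, the operators $M$ and $M^{\rm t}$ have the same blocks, each of norm at most $|\kappa|^n$. Hence $\|M\|\le\binom Np|\kappa|^n$ on that edge. The function
$$\log\|M(u)\|-nf_{pk}(u)-\frac{2\operatorname{Re}u}N\log\binom Np$$
is thus subharmonic, bounded above, and non-positive on both edges. By the Phragmén-Lindelöf principle it is non-positive in the strip. Multiplying over the rows gives the upper bound in (5).

## 5. A lower bound from a polynomial vector

To bound $\|G\|$ from below we need a trial vector. We take the polynomial solution of the exchange relations studied in [14,15]. Its construction is short enough to repeat.

Consider $NK$ strands, divided into $N$ consecutive blocks of $K$. Let $e_0$ be the state in which block $\alpha$ has color $\alpha$, and let
$$\phi(z)=\prod_{\rm blocks}\ \prod_{i<j\ \text{in the block}}(1+z_i-z_j).$$
The operators
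$$t_i=\frac{1-s_i}{z_i-z_{i+1}}-s_i$$
define an action of the symmetric group on polynomials; they are the operators $-\hat s_i$ of [15]. If $i$ and $i+1$ lie in one block, then $t_i\phi=\phi$. So the sum
$$\Psi(z)=\sum_{g\in S_{NK}/(S_K)^N}(t_g\phi)(z)\;P_ge_0$$
is well defined and satisfies $t_i\Psi=P_i\Psi$. This relation can be rewritten as
$$\Psi(s_iz)=R_i(z_i-z_{i+1})\Psi(z). \tag{7}$$
The vector $\Psi$ has two further properties.

*Its degree is small.* Add $u$ to any $\nu$ of the variables. If $\nu_\alpha$ of them lie in block $\alpha$, the degree of $\phi$ in $u$ is
$$\sum_\alpha\nu_\alpha(K-\nu_\alpha)\le\frac{\nu(NK-\nu)}N . \tag{8}$$
A bound that holds for every choice of $\nu$ variables is preserved by $s_i$ and by division by $z_i-z_{i+1}$. It is therefore preserved by $t_i$, and holds for $\Psi$.

*It does not vanish on strings.* Let $z$ consist of strings of length at most $N$ whose centers have distinct imaginary parts. By (7) at argument one, $\Psi(z)$ is antisymmetric in each string.

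To see that $\Psi(z)\ne0$, label the strands $1,\dots,N,1,\dots,N,\dots$ from the left. The labels within a string are distinct, and we rearrange them to be increasing. Now sort all strands by label. This exchanges only strands of different strings, so all the matrices in (7) are invertible. After sorting, every block consists of strands of different strings. The component of $\Psi$ along $e_0$, which is $\phi$, is then nonzero.

We also use an elementary estimate. If $\psi$ is a nonzero vector-valued polynomial of degree at most $\Delta$, and $\xi>0$, then
$$\int_{-\infty}^\infty\Big|\log\frac{\|\psi(\xi+{\rm i}\eta)\|}{\|\psi({\rm i}\eta)\|}\Big|\,d\eta\le\pi\xi\Delta . \tag{9}$$
For $\psi(u)=u-\zeta$ the logarithm has constant sign and integral $\pi(|\xi-\operatorname{Re}\zeta|-|\operatorname{Re}\zeta|)$. Factorization gives (9) for scalar polynomials. The general case follows because $\log\|\psi\|$ is, up to a constant, the average of $\log|\langle v,\psi\rangle|$ over unit vectors $v$.

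Now take a grid with $\nu_1$ horizontal and $\nu_2$ vertical strands, with $\nu_1+\nu_2$ divisible by $N$. Give all horizontal strings the same center $u$. Displace the centers of all strings by small, distinct imaginary amounts, and call the resulting operator $G_\epsilon(u)$.

Let $\psi(u)$ and $\psi'(u)$ be the values of $\Psi$ before and after the horizontal strings have been moved. These are nonzero polynomials, of degree at most $\nu_1\nu_2/N$ by (8). By (7) we have $G_\epsilon\psi=\psi'$, and by (i) their norms agree on the imaginary axis. Therefore
$$\log\|G_\epsilon(\xi+{\rm i}\eta)\|\ge\log\frac{\|\psi'(\xi+{\rm i}\eta)\|}{\|\psi'({\rm i}\eta)\|}-\log\frac{\|\psi(\xi+{\rm i}\eta)\|}{\|\psi({\rm i}\eta)\|}.$$
We integrate this using (9). Since $\|G_\epsilon\|\le1$, Fatou's lemma lets us remove the displacements, and
$$\int_{-\infty}^\infty\log\|G(\xi+{\rm i}\eta)\|\,d\eta\ge-\frac{2\pi\xi\,\nu_1\nu_2}N . \tag{10}$$
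This is exactly the value (6), summed over the vertices of the grid.

To exploit the coincidence, return to the grid $G$ of Theorem 2. Let $G_\ell$ be an $\ell\times\ell$ array of copies of it, and put
$$F_\ell=\ell^{-2}\log\|G_\ell\|,\qquad\ell=N,2N,4N,\dots$$
The operator $G_\ell$ is a product of $\ell^2$ copies of $G$, and $G_{2\ell}$ is a product of four copies of $G_\ell$. So $F_\ell\le\log\|G\|\le0$, and $F_\ell$ decreases to a limit $F(u_1,\dots,u_m)$. In each variable $F$ is a decreasing limit of subharmonic functions, hence subharmonic or identically $-\infty$.

The upper bound in (5), applied to $G_\ell$, shows that
$$H=F-n\sum_if_{p_ik}(u_i)\le0 .$$
On the line $u_1=\dots=u_m=\xi+{\rm i}\eta$, with $0<\xi<N/2$, equations (6) and (10) and monotone convergence give $\int H\,d\eta\ge0$. Thus $H$ vanishes at some interior point.

A subharmonic function that attains its maximum at an interior point is constant. Applying this to one variable after another, we find $H=0$ everywhere. Since $F\le\log\|G\|$, the lower bound in (5) follows, and Theorem 2 is proved.

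As a check, take $m=p=k=1$ and expand (5) to first order in $u>0$. The lowest eigenvalue $E_n$ of the open spin chain $\sum_{i=1}^n(1+P_i)$ satisfies
$$-\tfrac2N\log N\le E_n+nf_{11}'(0)\le0 .$$
For $N=2$ formula (4) gives $-f_{11}'(0)=2-2\log2$, which is Hulthén's ground state energy [16].

## 6. The entropy

We now write the coloring problem as a grid. The orthogonal projection of $\Lambda^p\otimes\Lambda^k$ onto $\Lambda^{p+k}$ *merges* two sets of colors. It sends $e_S\otimes e_T$ to zero if $S$ and $T$ intersect, and otherwise to
$$(-1)^{I(S,T)}\binom{p+k}p^{-1/2}e_{S\cup T}.$$
Here $I(S,T)$ counts the pairs $\alpha\in S$, $\beta\in T$ with $\alpha>\beta$. The transposed map *splits* a set.

For a row of sets put $I=\sum_{i<j}I(S_i,S_j)$. Merging two neighbors $S,T$ lowers $I$ by $I(S,T)$, and splitting raises it by the same amount. In any network of merges and splits the total sign therefore depends only on the initial and final states, and no cancellation occurs (compare [10]).

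Take vertical strings of length $k=a+b$, and $2m$ horizontal strings which alternate between
$$(p,u)=\big(a,\tfrac b2\big)\quad\text{and}\quad(p,u)=\big(d,\tfrac{N-c}2\big).$$
A string of the first kind crosses first. If $a=0$ the strings of the first kind are omitted. Because $a\le c$, the conditions of Theorem 2 hold.

Let $S_j$ be the set of colors on the two upper edges of the $j$-th black vertex in a row.

By (iii), the first string splits $S_j$ into sets $B_j$ and $A_j$ of sizes $b$ and $a$, and merges $A_{j-1}$ with $B_j$. These last two sets are the lower edges of the $j$-th white vertex.

By (ii), the second string merges $D_{j-1}$, of size $d$, with $A_{j-1}\cup B_j$. The complement $C_j$ of the result is the fourth edge of that white vertex. The string then splits the result into $S_j'$ and $D_j$. The sets $C_j$ and $D_j$ are the lower edges of the next black vertex, and $S'_j$ is left for its upper edges.

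The terms contributing to the matrix elements of $G$ thus correspond to colorings. Each has absolute value $\mu^{-mn}$, with
$$\mu=\binom{a+b}a\binom{a+b+d}d=\frac{(N-c)!}{a!\,b!\,d!}.$$
It remains to color the outer edges of the top and bottom rows. Hence
$$Z_{m,n}=\Big[\binom{a+b}a\binom{c+d}c\Big]^n\mu^{mn}\sum_{\rm entries}|G|.$$
The bracket lies between $1$ and $2^N$. The sum lies between $\|G\|$ and $\|G\|$ times the dimension, which is at most $2^{N(2m+n)}$. The right side of (5) is at most $2^{2mN}$. So Theorem 2 gives (2) with
$$\log W=\log\mu+f_{ak}\big(\tfrac b2\big)+f_{dk}\big(\tfrac{N-c}2\big).$$

To evaluate this we apply
$$4\sinh\alpha\,\sinh\beta\,\sinh(\alpha+\beta)=\sinh2(\alpha+\beta)-\sinh2\alpha-\sinh2\beta$$
to both integrals (4). The terms with $\sinh2ky$ cancel, leaving
$$\log\frac W\mu=\int_0^\infty\big(g_a+g_b+g_d-g_{N-c}\big)\frac{dy}y,$$
where
$$g_r=\frac{e^{-(N+1)y}\sinh2ry}{2\sinh y\,\sinh Ny}=\sum_{j=1-r}^r\frac{e^{-2(N+j)y}}{1-e^{-2Ny}} .$$
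Malmstén's integral for $\log\Gamma$ implies, for $x_j>0$ and $\sum c_j=\sum c_jx_j=0$, that
$$\int_0^\infty\sum_j\frac{c_j\,e^{-x_jy}}{1-e^{-y}}\,\frac{dy}y=\sum_jc_j\log\Gamma(x_j).$$
It applies here because the sum in $g_r$ has $2r$ terms, their indices add up to $r$, and $a+b+d=N-c$. By the reflection formula,
$$\frac1{r!}\prod_{j=1-r}^r\Gamma\Big(1+\frac jN\Big)=\Big(\frac{2\pi}N\Big)^rw(r).$$
Therefore $W=w(a)w(b)w(d)/w(N-c)$. The reflection formula and $\prod_{j=1}^{N-1}2\sin(\pi j/N)=N$ give $w(c)\,w(N-c)=1/(2\pi N)$. This yields (1) and completes the proof of Theorem 1.

In [3,4] the four-coloring problem is studied on a cylinder of even circumference $L$, with rows along a lattice axis. Theorem 1 also determines the growth of the largest eigenvalue $\Lambda_L$ of that transfer matrix.

Let $Z(L,M)$ count the colorings of an $L\times M$ rectangle along the axes, with free boundaries. Such counts are submultiplicative when a region is cut into pieces. Packing each kind of rectangle with copies of the other, we obtain from (2) that $Z(L,M)\ge W^{LM/2}$ and $Z(L,L)^{1/L^2}\to W^{1/2}$.

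The transfer matrix $T_M$ of an open strip of width $M$ is symmetric, and its largest eigenvalue is then at least $W^{M/2}$. The number of colorings of a cylinder of length $M$ is $\operatorname{tr}T_M^L$. For even $L$ it lies between $W^{LM/2}$ and $Z(L,M)$. Letting $M\to\infty$ we find
$$W^{L/2}\le\Lambda_L\le Z(L,L)^{1/L},\qquad\lim_{L\to\infty,\ L\ \rm even}\Lambda_L^{1/L}=\frac{\Gamma(1/4)^2}{\sqrt2\,\pi^{3/2}} .$$

## 7. The octagonal rectangle-triangle tiling

Let $a=b=c=d=1$ and take the colors in $\mathbb Z_4$. Number the edges at a black vertex $j=0,1,2,3$ counterclockwise, starting in the south-east. An edge keeps its number at its white end. If edge $j$ has color $\alpha_j$, we call $\alpha_j-j\in\mathbb Z_4$ its *state*.

Let $\varepsilon_\alpha$ be the unit vector at angle $\alpha\pi/2$. At each vertex let $\mathcal A\in\{0,\pm1\}$ be the signed area of the closed path with steps $\varepsilon_{\alpha_0},\dots,\varepsilon_{\alpha_3}$. Let $\delta$ be the number of its edges in state 2 or 3. We give the vertex the weight
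$$x^{(\mathcal A+\delta-1)/2},\qquad x>0. \tag{11}$$
At $x=1$ this is the four-coloring problem. We show that *the model (11) belongs to a commuting family for every $x>0$, and becomes the octagonal tiling as $x\to0$.*

For the first statement we use fields of the Perk-Schultz type [17], as was done for the square-triangle tiling in [18]. For a row of sets put
$$\Theta=\tfrac14\sum_{i<j}\varepsilon_{S_i}\times\varepsilon_{S_j},\qquad\varepsilon_S=\sum_{\alpha\in S}\varepsilon_\alpha .$$
Conjugate all R-matrices by the diagonal matrix $(-1)^Ix^{-\Theta}$. As the exchange of two strings conserves their total color content, the new matrices $R_x^{pk}(u)$ still act on two strings only. They solve the YB equation.

At a white vertex the sets $(D,A,B)$ are merged, and at a black vertex a set is split into $(B,A,D)$. In both cases $\Theta$ changes by
$$-\tfrac14(\varepsilon_D\times\varepsilon_A+\varepsilon_D\times\varepsilon_B+\varepsilon_A\times\varepsilon_B)=-\mathcal A/2 .$$
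The conjugation therefore removes the signs and produces the factor $x^{\mathcal A/2}$.

The factor $x^{\delta/2}$ amounts to a weight $x^{\chi(s)}$ for every edge in state $s$, with $\chi=0,0,1,1$ for $s=0,1,2,3$. On a cylinder the number of vertical strings that contain a given color is conserved. This fixes the color counts on the edges $B$ and $C$ in terms of those on $A$ and $D$. Since $\chi(s+2)=1-\chi(s)$, what remains is one and the same weight $x^{\chi(\alpha)+\chi(\alpha-1)-1}$ for color $\alpha$ on the horizontal edges $A$ and $D$.

Let $T(u)$ be the periodic row of matrices $R_x^{12}(u)$ with this horizontal field. The field on two horizontal lines commutes with $R_x^{11}$, so the YB equation gives $[T(u),T(v)]=0$. The diagonal transfer matrix of (11) equals $T(3/2)\,T(1/2)$, up to a positive factor that depends only on the conserved numbers.

For the second statement we recall the lattice form of the tiling [3]. Its edges are rotated over $\pm\pi/8$ onto the sides and diagonals of a square lattice, which we take dual to the colored one. Each square is then cut by a long edge into two halves. Each half is a triangle or half of a deformed rectangle.

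Give a side of a square the state 0 or 1 if it is a short edge that was rotated clockwise or counterclockwise, respectively. Give it the state 3 or 2 if it is the diagonal of a rectangle whose long edges were rotated in these respective senses.

The edges of a triangle are all rotated in the same sense, and adjacent edges of a rectangle in opposite senses. Read counterclockwise, the two legs of a half square are thus $00$ or $13$ for a long edge of the first kind, and $11$ or $20$ for one of the second kind. Joining two halves gives the fourteen configurations of [3]. They form the first three lines of the following table, which lists words up to cyclic rotation.

| states | number | $\mathcal A$ | $\delta$ | weight |
|---|---|---|---|---|
| 0000, 1111 | 2 | $1$ | 0 | $1$ |
| 1300, 2011 | 8 | $0$ | 1 | $1$ |
| 1313, 2020 | 4 | $-1$ | 2 | $1$ |
| 3122, 0233 | 8 | $0$ | 3 | $x$ |
| 2222, 3333 | 2 | $1$ | 4 | $x^2$ |

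In every line the four colors are distinct, so the table lists all 24 vertices of the coloring problem. As $x\to0$ precisely the fourteen vertices of the tiling survive, each with weight $+1$. The squares 0000 and 1111 can be cut into triangles in two ways, so each way has weight $1/2$. This is the same factor that the BA for the tiling requires [3].

The YB equation proposed in [3] has four states on every line. Ours has six states on the vertical lines, and its transfer matrix runs along the diagonal of the lattice.

## 8. Summary

The three-coloring of the honeycomb lattice and the four-coloring of the square lattice are members of an infinite family of integrable coloring problems. We have proved the formula (1) for the entropy of all of them, with an error of the order of the perimeter. This includes the two values known from the Bethe Ansatz.

The proof gives the free energy of the underlying $sl_N$ vertex models with $p+k\le N$ throughout the strip of the inversion relation method. The analyticity which that method assumes is here a consequence of two matching bounds. The argument gives no information on the excited states.

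The octagonal tiling is a limit of the four-coloring problem in suitable fields, with positive weights throughout. Our bounds do not extend to that limit, and the corresponding question for the decagonal tiling is not addressed here.
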